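\documentclass[reqno,11pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\let\leq\leqslant
\let\geq\geqslant
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\fr}{\mathrm{f}}

\title[A critical point in finite Abelian lattice gauge theories]{Vanishing of the string tension and the mass gap in three-dimensional finite Abelian lattice gauge theories}
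\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider lattice gauge theory on \(\Z^3\) with the Wilson action and structure group \(\Z_N\), where \(N\geq 4\) is even, and prove that its deconfinement transition is of second order. As the inverse coupling increases to the end point of the confined phase, both the string tension and the mass gap tend to zero, and at the end point itself the correlation length is infinite. We also show that the exponential decay of correlations known at weak coupling persists until the mass gap closes continuously, and that there is no latent heat at any coupling.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Lattice gauge theories were proposed by Wegner~\cite{wegner} and Wilson~\cite{wilson}, and they are the usual starting point for attempts to construct gauge theories in the continuum; see~\cite{chatterjee}. Two numbers describe such a theory at large distances. The string tension is the coefficient in the area law for Wilson loops, and the mass gap is the rate at which correlations decay. A continuum limit can only be taken at a coupling where these numbers, measured in lattice units, tend to zero. One would therefore like to know which theories have such a critical point.

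When the structure group is finite, both ends of the range of couplings are well understood. At strong coupling there is a mass gap and an area law~\cite{os}. At weak coupling, exponential decay of correlations was proved by Forsstr\"om~\cite{forsstrom} for Abelian groups and by Adhikari and Cao~\cite{ac} in general. These arguments need a small parameter, and they give no information on how either phase ends.

In four dimensions, the deconfinement transition of the \(\Z_N\) theory is believed to be of first order. In three dimensions, simulations indicate a continuous transition for every \(N\neq 3\), with the exponents of the XY model when \(N\geq5\)~\cite{bc,borisenko}. For \(N=2\), continuity follows by duality from theorems on the Ising model~\cite{blp,lp,ads,raoufi}, and the dual of the theory with \(N=4\) is a pair of independent Ising models. For larger \(N\), the dual model is neither an Ising nor a Potts model, and we know of no published result on the order of the transition. In this paper we determine it for all even \(N\).

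\subsection{Lattice gauge theory with structure group \texorpdfstring{\(\Z_N\)}{ZN}}

A finite Abelian group with a faithful irreducible representation is cyclic. We may therefore take the structure group to be
\[
\Gamma\coloneqq (2\pi/N)\Z\,/\,2\pi\Z,
\]
with the representation \(j\mapsto e^{ij}\). Let \(B\) be a box in \(\Z^3\). A configuration \(\sigma\) assigns an element of \(\Gamma\) to each oriented edge of \(B\), and changes sign when the orientation is reversed. For an oriented plaquette \(p\), let \((d\sigma)_p\) be the sum of \(\sigma\) over the boundary of \(p\). For \(\beta>0\), the Wilson action with free boundary conditions gives \(\sigma\) the probability
\[
Z_{B,\beta}^{-1}\exp\Bigl(\beta\sum_{p}\cos (d\sigma)_p\Bigr),
\]
where each plaquette of \(B\) is counted once. (In~\cite{forsstrom} both orientations are counted, which changes \(\beta\) by a factor of two.) We write \(\E_{B,\beta}\) for the expectation.

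A \emph{local function} is a function of finitely many of the variables \((d\sigma)_p\). For such \(f\), the limit \(\E_\beta[f]\) of \(\E_{B,\beta}[f]\) as \(B\uparrow\Z^3\) exists and is translation invariant, by Ginibre's inequality~\cite{ginibre}. The \emph{free energy} is the limit of \(|B|^{-1}\log Z_{B,\beta}\) along cubes.

\subsection{The string tension and the mass gap}

For a rectangle \(R\) made of \(|R|\) plaquettes in a coordinate plane, the Wilson loop is \(\mathcal W_R\coloneqq\prod_{p\in R}e^{i(d\sigma)_p}\). If \(R_\ell\) is a square of side \(\ell\), the \emph{string tension} is
\[
\tau(\beta)\coloneqq\limsup_{\ell\to\infty}\,-\ell^{-2}\log\E_\beta[\mathcal W_{R_\ell}].
\]
Let \(T_x\) denote translation by \(x\), and let \(|x|\) be the maximum norm. The \emph{mass gap} \(\gap(\beta)\) is the supremum of all \(a\geq0\) such that, for all local functions \(f\) and \(g\),
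\[
\bigl|\Cov_\beta(f,T_xg)\bigr|\leq C_{f,g}\,e^{-a|x|},\qquad x\in\Z^3 .
\]

\subsection{Main results}

Our first result says that confinement disappears continuously.

\begin{theorem}\label{theorem: tension}
Let \(N\geq4\) be even. There is \(\beta_c\in(0,\infty)\) with the following properties.
\begin{enumerate}[label=(\roman*)]
\item For every \(\beta<\beta_c\) there is \(c>0\) such that \(\E_\beta[\mathcal W_R]\leq e^{-c|R|}\) for all rectangles \(R\).
\item For every \(\beta\geq\beta_c\) we have \(\tau(\beta)=0\).
\item We have \(\tau(\beta)\to0\) as \(\beta\uparrow\beta_c\).
\end{enumerate}
\end{theorem}

Our second result says that the correlation length diverges at \(\beta_c\). It also describes how the weak coupling phase ends.

\begin{theorem}\label{theorem: gap}
Let \(N\geq4\) be even. There is \(\beta_+\in[\beta_c,\infty)\) with the following properties.
\begin{enumerate}[label=(\roman*)]
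\item For every \(\beta>\beta_+\) we have \(\gap(\beta)>0\).
\item For every \(\beta\in[\beta_c,\beta_+]\) we have \(\gap(\beta)=0\).
\item We have \(\gap(\beta)\to0\) as \(\beta\to\beta_c\), and \(\gap(\beta)=O\bigl((\beta-\beta_+)^{1/3}\bigr)\) as \(\beta\downarrow\beta_+\).
\end{enumerate}
\end{theorem}

On the way to these theorems we exclude first order transitions at every coupling.

\begin{theorem}\label{theorem: latent heat}
Let \(N\geq4\) be even. The free energy is continuously differentiable on \((0,\infty)\), and \(\beta\mapsto\E_\beta[f]\) is continuous on \((0,\infty)\) for every local function \(f\).
\end{theorem}

\begin{remark}
The action matters here, and not only the group. For the Potts action with \(N\geq3\), the transition is expected to be of first order, with a finite correlation length; see the discussion by Duncan and Schweinhart~\cite{ds}. The Potts and Wilson actions agree when \(N=3\), so the theorems are expected to fail for that value.
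\end{remark}

\begin{remark}
Three natural questions in three dimensions are left open. We do not treat odd \(N\geq5\), we do not prove that \(\beta_+=\beta_c\), and we do not prove that the mass gap is positive for all \(\beta<\beta_c\). We prove nothing about the four-dimensional theory.
\end{remark}

\begin{remark}
The central step is Proposition~\ref{proposition: energy}, which concerns the dual spin model. Its proof combines two facts. By an argument modelled on that of Vafa and Witten~\cite{vw}, the magnetization of an ergodic Gibbs measure can point in only finitely many directions. A small transverse field therefore has almost no effect. On the other hand, a correlation inequality bounds the response to a longitudinal field by the response to a transverse one. Together these leave no room for a jump in the energy.

The correlation inequalities have classical roots. Section~\ref{sec: comparison} builds on Ginibre~\cite{ginibre}, Lebowitz~\cite{lebowitz}, and Messager, Miracle-Sol\'e and Pfister~\cite{mmp}; with such inequalities, Pfister~\cite{pfister} described the translation invariant states of Abelian ferromagnets at points where the free energy is differentiable. Section~\ref{sec: reflections} adapts inequalities for two-component spins due to Monroe, Dunlop, and Kunz, Pfister and Vuillermot~\cite{monroe,dunlop,kpv}, and to Bricmont~\cite{bricmont}. We transfer them to the dual of the Wilson action by subdividing edges, as is commonly done for the Villain model.
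\end{remark}

\subsection{Structure of the paper}

Section~\ref{sec: preliminaries} introduces the dual spin model. Sections~\ref{sec: comparison} and~\ref{sec: reflections} contain the correlation inequalities, and Section~\ref{sec: direction} restricts the direction of the magnetization. Theorems~\ref{theorem: latent heat}, \ref{theorem: tension} and~\ref{theorem: gap} are then proved in Sections~\ref{sec: latent heat}, \ref{sec: tension} and~\ref{sec: gap} respectively.

\section{Preliminaries}\label{sec: preliminaries}

\subsection{The dual weight}

For \(j,s\in\Gamma\) let \(\chi(j,s)\coloneqq e^{iNjs/2\pi}\), and for a function \(U\) on \(\Gamma\) let \(\widehat U(s)\coloneqq\sum_jU(j)\chi(j,s)\). Define
\[
w_\beta(j)\coloneqq e^{\beta\cos j},\qquad W_\beta\coloneqq\widehat{w_\beta},\qquad \varepsilon=\varepsilon_\beta\coloneqq-\partial_\beta\log W_\beta .
\]
Let \(p_\beta\) be the law at time \(\beta\) of the random walk on \(\Gamma\) which starts at \(0\) and makes each of the steps \(\pm2\pi/N\) at rate \(1/2\). Its Fourier transform is \(e^{\beta(\cos j-1)}\), and so \(W_\beta=Ne^\beta p_\beta\). In particular, \(W_\beta\) is even and strictly positive. We set \(W_\infty\coloneqq1\), which is the limit of \(W_\beta/W_\beta(0)\).

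\subsection{Spin systems}

Consider a finite graph with oriented edges and a spin \(\theta_x\in\Gamma\) at each vertex. Some vertices may be \emph{frozen}, meaning that their spins are prescribed. A \emph{charge} is a finitely supported integer-valued function \(k\) on the vertices. It is \emph{neutral} if \(\sum_xk_x\equiv0\pmod N\). We write \(\delta_x\) for the unit charge at \(x\), and for an edge \(e=(x,y)\) we write \(\nabla_e\coloneqq\delta_x-\delta_y\) and \(\nabla_e\theta\coloneqq\theta_x-\theta_y\). For a probability measure \(\mu\), let
\[
\mu\langle k\rangle\coloneqq\mu\bigl(e^{ik\cdot\theta}\bigr).
\]
This depends only on \(k\) modulo \(N\).

A \emph{spin system} is a probability measure with weights
\begin{equation}\label{eq: system}
\prod_eW_{\beta_e}(\nabla_e\theta-\xi_e)\;\exp\Bigl(\sum_l\eta_l\cos(l\cdot\theta)\Bigr),
\end{equation}
where \(\beta_e\in(0,\infty]\), \(\xi_e\in\Gamma\), \(\eta_l\geq0\), and \(l\) runs over finitely many charges. It is \emph{aligned} if all twists \(\xi_e\) and all frozen spins are zero.

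For a finite set \(\Lambda\subseteq\Z^3\), we use two aligned systems with \(\beta_e=\beta\) and \(\eta=0\). The system \(\mu^\fr_{\Lambda,\beta}\) lives on the edges with both end points in \(\Lambda\) and has no frozen vertices. The system \(\mu^+_{\Lambda,\beta}\) lives on the edges with at least one end point in \(\Lambda\), and the vertices outside \(\Lambda\) are frozen. We omit \(\beta\) when it is fixed.

\subsection{Duality}

Let \(\Lambda\) be the set of \(3\)-cells of \(B\), viewed as a box in the dual lattice. The plaquettes of \(B\) correspond to the edges of \(\mu^+_\Lambda\), and we identify the two. If \(f\) is a function on \(\Gamma^P\), where \(P\) is a finite set of plaquettes, define
\[
f^*(s)\coloneqq\sum_{j\in\Gamma^P}f(j)\prod_{p\in P}\frac{w_\beta(j_p)\chi(j_p,s_p)}{W_\beta(s_p)},\qquad s\in\Gamma^P .
\]
The map \(f\mapsto f^*\) is a linear bijection which depends continuously on \(\beta\). If \(f\) and \(g\) depend on disjoint sets of plaquettes, then \((fg)^*=f^*g^*\).

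\begin{lemma}\label{lemma: duality}
Up to a factor which does not depend on \(\beta\), \(Z_{B,\beta}\) is the partition function \(Z^+\) of \(\mu^+_{\Lambda,\beta}\), and
\[
\E_{B,\beta}[f(d\sigma)]=\mu^+_{\Lambda,\beta}\bigl(f^*(\nabla\theta)\bigr).
\]
In particular, \(\E_{B,\beta}[\mathcal W_R]=Z^\xi/Z^+\), where \(Z^\xi\) is the partition function with the twist \(-2\pi/N\) on each edge that crosses \(R\).
\end{lemma}

\begin{proof}
By the Poincar\'e lemma (see~\cite[Section~2]{forsstrom}), \(\sigma\mapsto d\sigma\) is a homomorphism onto the closed \(2\)-forms in \(B\). These are the \(\Gamma\)-valued flows \(j\) on the dual edges which are divergence free at every vertex of \(\Lambda\). The indicator function of this condition is \(N^{-|\Lambda|}\sum_{\theta}\prod_e\chi(j_e,\nabla_e\theta)\), with \(\theta=0\) outside \(\Lambda\). Insert this expression and sum over \(j\). For the last claim, note that \(e^{ij}=\chi(j,2\pi/N)\).
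\end{proof}

\subsection{Notation and standing assumptions}

From now on, \(N\geq4\) is even. Constants \(c,C\in(0,\infty)\) may depend on \(N\), and can be chosen uniformly for \(\beta\) in compact subsets of \((0,\infty)\). They never depend on \(\Lambda\). We use the Griffiths and FKG inequalities and the random-cluster representation of the Ising model as presented in~\cite{fv,grimmett}, and basic facts on Gibbs measures from~\cite{georgii}.

\section{Comparing two spin systems}\label{sec: comparison}

We say that a kernel is \emph{positive} if it is a positive semidefinite matrix. Pointwise products and exponentials of positive kernels are positive, and the sum of all entries of a positive kernel is non-negative.

\begin{definition}
Let \(\mu\) and \(\mu'\) be probability measures on spin configurations, with \(\mu'\) invariant under \(\theta\mapsto-\theta\). We write \(\mu\preceq\mu'\) if the kernel
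\begin{equation}\label{eq: gram}
\mathcal B(a,b)\coloneqq\mu\Bigl\langle\frac{a-b}2\Bigr\rangle\,\mu'\Bigl\langle\frac{a+b}2\Bigr\rangle
\end{equation}
is positive on each class of charges modulo \(2\), and the same holds with \(\mu\) replaced by \(\mu'\). In this case we let \(D(k)\coloneqq\mu'\langle k\rangle-\re\mu\langle k\rangle\).
\end{definition}

This relation is preserved under weak limits and under averaging of \(\mu\).

\begin{lemma}\label{lemma: ordered}
Let \(\mu\) and \(\mu'\) be spin systems on the same graph, with the same frozen vertices. Assume that \(\mu'\) is aligned, that \(\beta'_e\leq\beta_e\) for all \(e\), and that \(\eta'_l\geq\eta_l\) for all \(l\). Then \(\mu\preceq\mu'\).

Moreover, suppose that \(\beta_e=\beta'_e=\beta<\infty\), and for an even function \(g\colon\Gamma\to\R\) let
\[
\Delta_e(g)\coloneqq\mu'\bigl(g(\nabla_e\theta)\bigr)-\mu\bigl(g(\nabla_e\theta-\xi_e)\bigr).
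\]
Then
\begin{equation}\label{eq: energy dominates}
|\Delta_e(g)|\leq C\,\|g\|_\infty\,\Delta_e(\varepsilon).
\end{equation}
\end{lemma}

\begin{proof}
Let \(\Gamma'\coloneqq(\pi/N)\Z/2\pi\Z\). The map \((\varphi,\psi)\mapsto(\varphi+\psi,\varphi-\psi)\) is two-to-one from the set of pairs in \(\Gamma'\) with \(\varphi-\psi\in\Gamma\) onto \(\Gamma^2\). For even functions \(U,V\) on \(\Gamma\), define a kernel on \(\Gamma'\) by
\[
[U,V](\varphi,\psi)\coloneqq U(\varphi+\psi)\,V(\varphi-\psi)\,\mathbf 1\{\varphi-\psi\in\Gamma\}.
\]
Let \(F(\varphi,p)\coloneqq e^{iN\varphi p/\pi}\) be the Fourier matrix of \(\Gamma'\). We claim that
\begin{equation}\label{eq: fourier}
[\widehat U,\widehat V]=\tfrac12\,F\,[V,U]\,F^* .
\end{equation}
If \(\varphi-\psi\in\Gamma\), this follows by writing the summation variables of \(\widehat U\) and \(\widehat V\) as \(p-q\) and \(p+q\). If \(\varphi-\psi\notin\Gamma\), then the substitution \((p,q)\mapsto(p+\pi,q+\pi)\) changes the sign of the right-hand side, and both sides vanish.

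For \(\beta'\leq\beta\), the kernel
\[
[w_{\beta'},w_\beta](\varphi,\psi)=\exp\bigl((\beta+\beta')\cos\varphi\cos\psi+(\beta-\beta')\sin\varphi\sin\psi\bigr)\,\mathbf 1\{\varphi-\psi\in\Gamma\}
\]
is positive. By~\eqref{eq: fourier}, so is \([W_\beta,W_{\beta'}]\). Infinite values of the parameters are obtained as limits.

Now let \(\theta\sim\mu\) and \(\theta'\sim\mu'\) be independent, and substitute \(\theta=\varphi+\psi\) and \(\theta'=\varphi-\psi\). At a frozen vertex, take \(\varphi_x=\psi_x\) to be a fixed half of \(\theta_x\). The joint weight becomes a kernel \(\mathcal K(\varphi,\psi)\), which is a product of three kinds of factors. Each vertex contributes \(\mathbf 1\{\varphi_x-\psi_x\in\Gamma\}\). Each edge contributes
\[
[W_{\beta_e},W_{\beta'_e}](\nabla_e\varphi-\xi_e/2,\ \nabla_e\psi-\xi_e/2).
\]
Each charge \(l\) contributes
\[
\exp\bigl((\eta'_l+\eta_l)\cos(l\cdot\varphi)\cos(l\cdot\psi)+(\eta'_l-\eta_l)\sin(l\cdot\varphi)\sin(l\cdot\psi)\bigr).
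\]
All these factors are positive kernels. Since \(\mathcal B(a,b)\) is a positive multiple of \(\sum_{\varphi,\psi}e^{ia\cdot\varphi}\,\mathcal K(\varphi,\psi)\,e^{-ib\cdot\psi}\), it is positive too. The same argument applies with \(\mu=\mu'\), and so \(\mu\preceq\mu'\).

For the second claim, write \(W=W_\beta\) and \(w=w_\beta\). Up to a positive factor which does not depend on \(g\), the number \(\Delta_e(g)\) is the sum of all entries of \(\mathcal K\) after the kernel \([W,W]\) at \(e\) has been replaced by
\[
M_g\coloneqq[W,gW]-[gW,W].
\]
It is therefore enough to show that \(C\|g\|_\infty M_\varepsilon\pm M_g\) is positive. The kernel \(M_g\) is symmetric and odd in each variable, so it annihilates even functions. It remains to show that \(M_\varepsilon\) is strictly positive on odd functions. Since \(\varepsilon W\) is the Fourier transform of \(-w\cos\), equation~\eqref{eq: fourier} gives \(M_\varepsilon=FLF^*\), where
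\[
L(\varphi,\psi)\coloneqq\sin\varphi\,\sin\psi\;e^{2\beta\cos\varphi\cos\psi}\,\mathbf 1\{\varphi-\psi\in\Gamma\}.
\]
The matrix \(F^*\) is a bijection on odd functions. If \(y\) is odd, then
\[
\langle y,Ly\rangle=\sum_{I\in\Gamma'/\Gamma}\ \sum_{n\geq0}\frac{(2\beta)^n}{n!}\,\Bigl|\sum_{\varphi\in I}y(\varphi)\sin\varphi\,\cos^n\varphi\Bigr|^2 .
\]
Here \(y(\varphi)\sin\varphi\) is a function of \(\cos\varphi\). Hence the sum vanishes only if \(y(\varphi)\sin\varphi=0\) for all \(\varphi\). As \(y(0)=y(\pi)=0\), this means that \(y=0\).
\end{proof}

\begin{lemma}\label{lemma: gram}
Let \(\mu\preceq\mu'\). Then, for all charges \(k\) and \(l\),
\begin{gather}
|\mu\langle k\rangle|\leq\mu'\langle k\rangle,\label{eq: domination}\\
\mu'\langle k+l\rangle\,\mu'\langle k-l\rangle\geq\mu'\langle k\rangle^2\,\mu'\langle l\rangle^2,\label{eq: product}\\
\bigl(\mu'\langle k+l\rangle\re\mu\langle k\rangle-\mu'\langle k\rangle\re\mu\langle k+l\rangle\bigr)^2\leq D(l)\,D(l+2k).\label{eq: ratio}
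\end{gather}
\end{lemma}

\begin{proof}
Each is the Cauchy--Schwarz inequality for a kernel of the form~\eqref{eq: gram}. For~\eqref{eq: domination}, use the vectors \(\mathbf 1_k\) and \(\mathbf 1_{-k}\). For~\eqref{eq: product}, replace \(\mu\) by \(\mu'\) and use \(\mathbf 1_{k+l}\) and \(\mathbf 1_{k-l}\). For~\eqref{eq: ratio}, let \(y_a\coloneqq\mathbf 1_a-\mathbf 1_{-a}\). Then
\[
\tfrac12\langle y_a,\mathcal By_b\rangle=\mu'\Bigl\langle\frac{a+b}2\Bigr\rangle\re\mu\Bigl\langle\frac{a-b}2\Bigr\rangle-\mu'\Bigl\langle\frac{a-b}2\Bigr\rangle\re\mu\Bigl\langle\frac{a+b}2\Bigr\rangle,
\]
which equals \(D(a)\) when \(a=b\). Take \(a=l+2k\) and \(b=l\).
\end{proof}

Note that~\eqref{eq: product} implies \(\mu'\langle k+l\rangle\geq\mu'\langle k\rangle^2\mu'\langle l\rangle^2\).

\begin{lemma}\label{lemma: local}
Let \(\mu\preceq\mu'\), and let \(S\) be a finite connected set of edges with \(\mu'\langle\nabla_e\rangle\geq c_0>0\) for all \(e\in S\). Then every neutral charge \(k\) supported on the vertices of \(S\) satisfies
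\[
D(k)\leq C_{S}\max_{e\in S}D(\nabla_e),
\]
where \(C_S\) depends only on \(N\), \(|S|\) and \(c_0\).
\end{lemma}

\begin{proof}
Modulo \(N\), each such \(k\) is a sum of at most \(N|S|\) charges \(\nabla_e\) with \(e\in S\). By~\eqref{eq: product}, the numbers \(\mu'\langle k\rangle\) are therefore bounded from below. Let \(D_*\) be the maximum of \(D(k)\) over these charges, and let \(r(k)\coloneqq\re\mu\langle k\rangle/\mu'\langle k\rangle\). By~\eqref{eq: ratio},
\[
|r(k+\nabla_e)-r(k)|\leq C_S\bigl(D(\nabla_e)D_*\bigr)^{1/2}.
\]
Since \(r(0)=1\) and \(D(k)\leq1-r(k)\), it follows that \(D_*\leq C_S(D_*\max_eD(\nabla_e))^{1/2}\).
\end{proof}

If \(\mu'\) is an aligned system with \(\beta'_e=\beta\) on \(S\), then one can take \(c_0=e^{-2\beta}\). To see this, use~\eqref{eq: domination} to remove all edges except \(e\). Suppose next that \(\mu\) is such a system, and let \(\mu'\) be obtained from \(\mu\) by adding the term \(\eta\cos(l\cdot\theta)\). Dividing by \(\eta\) and letting \(\eta\downarrow0\) in Lemma~\ref{lemma: local}, we get
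\begin{equation}\label{eq: local covariance}
0\leq\Cov_\mu\bigl(\cos(k\cdot\theta),\cos(l\cdot\theta)\bigr)\leq C_S\max_{e\in S}\Cov_\mu\bigl(\cos\nabla_e\theta,\cos(l\cdot\theta)\bigr).
\end{equation}

We end this section by passing to infinite volume. Freezing a spin at \(0\) is the limit \(\eta_{\delta_x}\to\infty\). Hence, by~\eqref{eq: domination}, \(\mu^+_{\Lambda,\beta}\langle k\rangle\) decreases in \(\Lambda\), \(\mu^\fr_{\Lambda,\beta}\langle k\rangle\) increases in \(\Lambda\), and both decrease in \(\beta\). The limits \(\mu^+_\beta\) and \(\mu^\fr_\beta\) are invariant under all lattice symmetries. They belong to the set \(\mathcal G_\beta\) of translation invariant Gibbs measures for the edge weight \(W_\beta\).

Let \(\mu\) be any Gibbs measure for this weight. By averaging Lemma~\ref{lemma: ordered} over boundary conditions, we see that \(\mu\preceq\mu^+_\beta\), and that~\eqref{eq: energy dominates} holds for this pair. By~\eqref{eq: domination}, \(\mu^+_\beta\) is an extremal Gibbs measure, and so it is mixing. We define
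\[
m(\beta)\coloneqq\mu^+_\beta\langle\delta_0\rangle,\qquad G_\beta(x)\coloneqq\mu^+_\beta\langle\delta_0-\delta_x\rangle .
\]
Then \(m\) is non-increasing, and \(G_\beta(x)\to m(\beta)^2\) as \(|x|\to\infty\).

\section{Two orthogonal reflections}\label{sec: reflections}

For \(\alpha\in\{0,\pi/N\}\), define
\[
u_x\coloneqq\cos(\theta_x-\alpha),\qquad v_x\coloneqq\sin(\alpha-\theta_x).
\]
Since \(N\) is even, both reflections \(\theta\mapsto\pi+2\alpha-\theta\) and \(\theta\mapsto2\alpha-\theta\) preserve \(\Gamma\). The first changes only the sign of \(u\), and the second changes only the sign of \(v\). At \(\theta=0\), both coordinates are non-negative. For a multiset \(A\) of vertices, we write \(u_A\coloneqq\prod_{x\in A}u_x\), and similarly for \(v_A\).

\begin{lemma}\label{lemma: components}
Consider an aligned spin system with \(\eta=0\), and multiply its weights by \(\exp\sum_x(h_xu_x+h'_xv_x)\), where \(h_x,h'_x\geq0\). Then \(\Cov(u_A,v_{A'})\leq0\) for all \(A\) and \(A'\).
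\end{lemma}

\begin{proof}
Replace each edge \(e\) with \(\beta_e<\infty\) by a path of \(n\) edges with weights \(e^{K\cos\nabla\theta}\), where \(K\) is determined by
\[
n\,e^{-K(1-\cos(2\pi/N))}=\beta_e/2 .
\]
We call the result the \emph{subdivided system}. Since \(N\geq4\), we have \(1-\cos s\geq2(1-\cos(2\pi/N))\) for all \(s\in\Gamma\smallsetminus\{0,\pm2\pi/N\}\). After normalization, the new weight thus gives mass \(\beta_e/2n+O(n^{-2})\) to each of \(\pm2\pi/N\), and mass \(O(n^{-2})\) to all other non-zero elements. Its \(n\)-fold convolution converges to \(p_{\beta_e}\). Hence the law of the original spins converges to the measure in the statement, and it is enough to treat the subdivided system.

Write \(u_x=a_xs_x\) and \(v_x=b_xt_x\), where \(a_x\coloneqq|u_x|\), \(b_x\coloneqq(1-a_x^2)^{1/2}\) and \(s_x,t_x\in\{\pm1\}\). By the two reflection symmetries, a uniform spin is obtained by taking \(a_x\), \(s_x\) and \(t_x\) independent, with uniform signs. Note that \(\cos(\theta_x-\theta_y)=u_xu_y+v_xv_y\). Given \(a\), the fields \(s\) and \(t\) are therefore independent ferromagnetic Ising models with non-negative external fields. Their couplings are \(Ka_xa_y\) and \(Kb_xb_y\).

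The law of \(a\) is a product measure weighted by the two Ising partition functions \(Z_s(a)\) and \(Z_t(b)\). By the Griffiths inequalities, all mixed second derivatives of \(\log Z_s\) in \(a\), and of \(\log Z_t\) in \(b\), are non-negative. As each \(b_x\) is a decreasing function of \(a_x\), both logarithms are supermodular in \(a\). The law of \(a\) thus satisfies the FKG inequality. By the Griffiths inequalities again, the conditional expectation of \(u_A\) is increasing in \(a\), and that of \(v_{A'}\) is decreasing. The claim follows.
\end{proof}

We need three consequences of this lemma and its proof.

\begin{lemma}\label{lemma: free and plus}
For all \(x,y\in\Z^3\), we have \(\mu^\fr_\beta\langle\delta_x-\delta_y\rangle\geq\mu^+_\beta\langle\delta_x-\delta_y\rangle-m(\beta)^2\).
\end{lemma}

\begin{proof}
Take \(\alpha=\pi/N\). Since \(\mu^+_\Lambda\) is invariant under \(\theta\mapsto-\theta\), we have
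\[
0\geq\Cov(u_x,v_y)=\sin\alpha\cos\alpha\,\bigl(\mu^+_\Lambda\langle\delta_x+\delta_y\rangle-\mu^+_\Lambda\langle\delta_x\rangle\,\mu^+_\Lambda\langle\delta_y\rangle\bigr).
\]
Hence \(\mu^+_\beta\langle\delta_x+\delta_y\rangle\leq m(\beta)^2\).

Now take \(\alpha=0\). In the subdivided version of \(\mu^+_\Lambda\), the frozen spins act on their neighbours \(z\) through terms \(h_zu_z\). Setting these \(h_z\) to zero gives the subdivided version of \(\mu^\fr_\Lambda\), with some dangling paths attached. By Lemma~\ref{lemma: components}, the expectation of \(v_xv_y\) decreases in each \(h_z\). Hence
\[
\mu^+_\beta(\sin\theta_x\sin\theta_y)\leq\mu^\fr_\beta(\sin\theta_x\sin\theta_y).
\]
Finally, \(2\sin\theta_x\sin\theta_y=\cos(\theta_x-\theta_y)-\cos(\theta_x+\theta_y)\), and \(\mu^\fr_\beta\langle k\rangle=0\) unless \(k\) is neutral.
\end{proof}

\begin{lemma}\label{lemma: lebowitz}
Let \(x_1,\dots,x_4\in\Lambda\), and write \(\theta_i\coloneqq\theta_{x_i}\) and \(G_{ij}\coloneqq\mu^\fr_\Lambda(\cos(\theta_i-\theta_j))\). Then, under \(\mu^\fr_\Lambda\),
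\[
\Cov\bigl(\cos(\theta_1-\theta_2),\cos(\theta_3-\theta_4)\bigr)\leq\tfrac12\bigl(G_{13}G_{24}+G_{14}G_{23}\bigr).
\]
\end{lemma}

\begin{proof}
For \(\{i,j,k\}=\{2,3,4\}\), let \(X_i\) be the expectation of \(\cos(\theta_1+\theta_i-\theta_j-\theta_k)\). The covariance in the statement equals \(\frac12(X_3+X_4)-G_{12}G_{34}\). With \(\alpha=\pi/N\), we have
\begin{align*}
2u_{x_1}u_{x_2}&=\cos(\theta_1-\theta_2)+\cos(\theta_1+\theta_2-2\alpha),\\
2v_{x_3}v_{x_4}&=\cos(\theta_3-\theta_4)-\cos(\theta_3+\theta_4-2\alpha).
\end{align*}
Only neutral charges have non-zero expectation. Lemma~\ref{lemma: components} therefore gives
\[
X_3+X_4-2G_{12}G_{34}\leq X_2+\cos(4\alpha)\,\mu^\fr_\Lambda\langle\delta_{x_1}+\dots+\delta_{x_4}\rangle\leq X_2 .
\]
Indeed, the last term in the middle is zero if \(N\geq6\) and non-positive if \(N=4\). Thus the covariance is at most \(X_2/2\). Permuting the points, we also get \(X_2+X_4-2G_{13}G_{24}\leq X_3\) and \(X_2+X_3-2G_{14}G_{23}\leq X_4\). Their sum is \(X_2\leq G_{13}G_{24}+G_{14}G_{23}\).
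\end{proof}

\begin{lemma}\label{lemma: interface}
Let the box \(\Lambda\) be cut in two by a horizontal plane, and let \(L\) be the layer of \(\Lambda\) just above this plane. Let \(Z^\pm\) be the partition function obtained from \(Z^+\) by changing the frozen spins below the plane to \(2\pi/N\). Then
\[
Z^\pm/Z^+\geq\prod_{x\in L}\bigl(1-\mu^+_\Lambda\langle\delta_x\rangle\bigr).
\]
\end{lemma}

\begin{proof}
We work with the subdivided version of \(\mu^+_\Lambda\), write \(\mathbf E\) for its expectation, and take \(\alpha=\pi/N\). The spins \(0\) and \(2\pi/N\) differ only in the sign \(t\). Hence \(Z^\pm/Z^+\) is the average over \(a\) of the corresponding ratio for the Ising model \(t\). This ratio is the probability, in the wired random-cluster model, that no open path joins the upper boundary to the lower one. Any such path meets \(L\), and \(x\) is joined to the boundary with probability \(\mathbf E[t_x\mid a]\). By the FKG inequality, first for the random-cluster model and then for \(a\),
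\[
Z^\pm/Z^+\geq\mathbf E\prod_{x\in L}\bigl(1-\mathbf E[t_x\mid a]\bigr)\geq\prod_{x\in L}\bigl(1-\mathbf E[t_x]\bigr).
\]
Since \(N\) is even, \(b_x\geq\sin\alpha\) for every value of the spin. As \(\mathbf E[t_x\mid a]\geq0\), we get \(\sin\alpha\,\mathbf E[t_x]\leq\mathbf E[v_x]=\sin\alpha\,\mathbf E[\cos\theta_x]\).
\end{proof}

\section{The direction of the magnetization}\label{sec: direction}

For \(\mu\in\mathcal G_\beta\), let \(M(\mu)\coloneqq\mu\langle\delta_0\rangle\). We view this complex number also as a vector \((M_1,M_2)\in\R^2\).

\begin{proposition}\label{proposition: direction}
If \(\mu\in\mathcal G_\beta\) is ergodic, then \(M(\mu)^N\) is real.
\end{proposition}

\begin{proof}
Let \(Q\) be a cube, and let
\[
g\coloneqq\im\Bigl(|Q|^{-1}\sum_{x\in Q}e^{i\theta_x}\Bigr)^N .
\]
By the ergodic theorem, it is enough to show that \(\mu(g)=0\) for every \(Q\).

The function \(g\) does not change if the same element of \(\Gamma\) is added to all spins, and it changes sign under \(\theta\mapsto-\theta\). It is thus a real and odd function of the differences \(s_e=\nabla_e\theta\) along a spanning tree \(\mathcal T\) of \(Q\). The Fourier coefficients of a real odd function are purely imaginary. Since \(w_\beta>0\), there is a real function \(r\) on \(\Gamma^{\mathcal T}\) such that
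\[
g(s)\prod_{e\in\mathcal T}W_\beta(s_e)=\sum_{j\in\Gamma^{\mathcal T}}i\,r(j)\prod_{e\in\mathcal T}w_\beta(j_e)\chi(j_e,s_e).
\]

Let \(\Lambda\) be a cube made of \(n\) disjoint translates of \(Q\). Let \(g_1,\dots,g_n\) and \(r_1,\dots,r_n\) be the corresponding translates of \(g\) and \(r\), and let \(\lambda\in(-1,1)\). We expand all edge weights in Fourier series and sum over the spins. This gives
\[
\mu^\fr_\Lambda\Bigl(\prod_{k=1}^n(1+\lambda g_k)\Bigr)=\frac{\sum_j\prod_ew_\beta(j_e)\prod_{k=1}^n\bigl(1+i\lambda r_k(j)\bigr)}{\sum_j\prod_ew_\beta(j_e)}\leq\bigl(1+\lambda^2\|r\|_\infty^2\bigr)^{n/2},
\]
where \(j\) runs over the divergence free flows in \(\Lambda\). The restriction of \(\mu\) to \(\Lambda\) has density at most \(e^{C|\partial\Lambda|}\) with respect to \(\mu^\fr_\Lambda\). By Jensen's inequality and translation invariance,
\[
n\,\mu\bigl(\log(1+\lambda g)\bigr)\leq C|\partial\Lambda|+n\lambda^2\|r\|_\infty^2 .
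\]
Letting \(n\to\infty\), we get \(\mu(\log(1+\lambda g))\leq\lambda^2\|r\|_\infty^2\). Since \(\lambda\) can have either sign, \(\mu(g)=0\).
\end{proof}

\section{The absence of latent heat}\label{sec: latent heat}

The aim of this section is to prove the following proposition and to deduce Theorem~\ref{theorem: latent heat}.

\begin{proposition}\label{proposition: energy}
Let \(\beta>0\) and \(\mu\in\mathcal G_\beta\). Then \(\mu\langle k\rangle=\mu^+_\beta\langle k\rangle\) for every neutral charge \(k\).
\end{proposition}

For \(h\in\R^2\), multiply the weights of \(\mu^\fr_{\Lambda,\beta}\) by \(\exp\sum_x(h_1\cos\theta_x+h_2\sin\theta_x)\), and let \(P(\beta,h)\) be the resulting pressure. By Lemma~\ref{lemma: duality}, \(P(\beta,0)\) is the free energy of the gauge theory up to an additive constant. In particular, it is convex in \(\beta\). For \(\mu\in\mathcal G_\beta\), let
\[
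\mathcal E(\mu)\coloneqq\sum_{i=1}^3\mu\bigl(\varepsilon_\beta(\theta_0-\theta_{\mathbf e_i})\bigr),
\]
where \(\mathbf e_1,\mathbf e_2,\mathbf e_3\) are the unit vectors. The tangents to the pressure are exactly the translation invariant Gibbs measures~\cite[Theorem~16.14]{georgii}. Hence the subgradients of \(P(\cdot,0)\) at \(\beta\) are the numbers \(-\mathcal E(\mu)\) with \(\mu\in\mathcal G_\beta\), and
\begin{equation}\label{eq: q}
q(h)\coloneqq\lim_{\eta\downarrow0}\frac{P(\beta+\eta,\eta h)-P(\beta,0)}{\eta}=\max_{\mu\in\mathcal G_\beta}\bigl(-\mathcal E(\mu)+h\cdot M(\mu)\bigr).
\end{equation}
The set \(\mathcal G_\beta\) is compact and convex, and its extreme points are ergodic. The maximum is therefore attained at an ergodic measure.

\begin{lemma}\label{lemma: affine}
The function \(f(x)\coloneqq q(x,0)\) is affine on \([0,\infty)\).
\end{lemma}

\begin{proof}
The function \(f\) is convex, even and \(1\)-Lipschitz. We first record two properties of \(P(\beta+\eta,\cdot)\), both of which pass to the limit \(q\).

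Expand the exponential of the field term into characters. The coefficients have the largest possible modulus, and are non-negative, when \(h\) points along the positive first axis. Since \(\mu^\fr_\Lambda\langle k\rangle\geq0\) for all \(k\), this gives
\begin{equation}\label{eq: axis}
q(h)\leq f(\|h\|_2).
\end{equation}

Next, let \(\alpha=\pi/N\), \(\mathbf u\coloneqq(\cos\alpha,\sin\alpha)\) and \(\mathbf v\coloneqq(\sin\alpha,-\cos\alpha)\). By Lemma~\ref{lemma: components}, the mixed derivative of the finite volume pressure in the directions \(\mathbf u\) and \(\mathbf v\) is non-positive in the quadrant spanned by these vectors. For \(h\) in this quadrant and \(a,b\geq0\), we thus have
\[
q(h)+q(h+a\mathbf u+b\mathbf v)\leq q(h+a\mathbf u)+q(h+b\mathbf v).
\]
Fix \(x>0\). For \(0<\delta<x\), take \(h=(x-\delta,0)\), \(a=2\delta\cos\alpha\) and \(b=2\delta\sin\alpha\). With \(\kappa\coloneqq\cos2\alpha\in[0,1)\), we obtain
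\begin{equation}\label{eq: square}
f(x-\delta)+f(x+\delta)\leq q(x+\kappa\delta,\ \delta\sin2\alpha)+q(x-\kappa\delta,\ -\delta\sin2\alpha).
\end{equation}

Let \(\Phi(\delta)\coloneqq f(x+\delta)+f(x-\delta)-2f(x)\). By convexity, \(0\leq\Phi(\kappa\delta)\leq\kappa\Phi(\delta)\). By~\eqref{eq: axis} and~\eqref{eq: square}, we have \(\Phi(\delta)\leq\Phi(\kappa\delta)+O(\delta^2)\), and hence \(\Phi(\delta)=O(\delta^2)\). So \(f\) is differentiable at \(x\). Being convex, it is continuously differentiable on \((0,\infty)\).

Now assume that \(f'(x)>0\). We claim that
\begin{equation}\label{eq: flat}
q(h)\leq f(h_1)\qquad\text{for all \(h\) close to \((x,0)\).}
\end{equation}
Let \(h^{(n)}\to(x,0)\), and let \(\mu_n\) be an ergodic maximizer in~\eqref{eq: q} at \(h^{(n)}\). Any limit point \(\mu\) of \((\mu_n)\) is a maximizer at \((x,0)\), so \(M(\mu)\) is a subgradient of \(q\) there. Thus \(M_1(\mu)=f'(x)\). Also \(M_2(\mu)=0\), because \(q(x,y)\leq f(x)+O(y^2)\) by~\eqref{eq: axis}. It follows that \(M(\mu_n)\to(f'(x),0)\). By Proposition~\ref{proposition: direction}, the argument of \(M(\mu_n)\) is a multiple of \(\pi/N\). Hence \(M_2(\mu_n)=0\) for large \(n\), and then
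\[
q(h^{(n)})=-\mathcal E(\mu_n)+h^{(n)}_1M_1(\mu_n)\leq f(h^{(n)}_1).
\]
This proves~\eqref{eq: flat}.

By~\eqref{eq: square} and~\eqref{eq: flat}, we have \(\Phi(\delta)\leq\Phi(\kappa\delta)\leq\kappa\Phi(\delta)\) for small \(\delta\), and so \(f\) is affine near \(x\). To sum up, \(f'\) is continuous and non-negative on \((0,\infty)\), and locally constant wherever it is positive. It is therefore constant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition: energy}]
Write \(m=m(\beta)\), and let \(\mathcal E_{\min}\) be the minimum of \(\mathcal E\) on \(\mathcal G_\beta\). We first show that
\begin{equation}\label{eq: minimal}
\mathcal E(\mu^+_\beta)=\mathcal E_{\min}.
\end{equation}

Suppose that \(m>0\). By~\eqref{eq: domination}, the maximum of \(M_1\) on \(\mathcal G_\beta\) is \(m\), and so \(f(x)/x\to m\) as \(x\to\infty\). By Lemma~\ref{lemma: affine}, \(f(1)=-\mathcal E_{\min}+m\). A maximizer \(\nu\) in~\eqref{eq: q} at \(h=(1,0)\) must then satisfy both \(\mathcal E(\nu)=\mathcal E_{\min}\) and \(M_1(\nu)=m\). For the pair \(\nu\preceq\mu^+_\beta\), this means that \(D(\delta_x)=0\) for all \(x\). By~\eqref{eq: product}, we have \(\mu^+_\beta\langle k\rangle>0\) for all \(k\). By~\eqref{eq: ratio}, the ratio \(\re\nu\langle k\rangle/\mu^+_\beta\langle k\rangle\) does not change when \(\delta_x\) is added to \(k\). It is thus always equal to one. Together with~\eqref{eq: domination}, this gives \(\nu=\mu^+_\beta\), and~\eqref{eq: minimal} follows.

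Suppose instead that \(m=0\). By Lemma~\ref{lemma: free and plus}, the pair \(\mu^\fr_\beta\preceq\mu^+_\beta\) has \(D(\nabla_e)=0\) for all \(e\). By Lemma~\ref{lemma: local}, \(\mathcal E(\mu^\fr_\beta)=\mathcal E(\mu^+_\beta)\). For \(\beta'>\beta\), the convexity of \(P(\cdot,0)\) gives \(\mathcal E(\mu^\fr_{\beta'})\leq\mathcal E_{\min}\). Moreover, \(\mu^\fr_{\beta'}\to\mu^\fr_\beta\) as \(\beta'\downarrow\beta\), because this limit and the limit \(\Lambda\uparrow\Z^3\) are both increasing. Hence~\eqref{eq: minimal} holds in this case as well.

Finally, let \(\mu\in\mathcal G_\beta\), and consider the pair \(\mu\preceq\mu^+_\beta\). The numbers \(\Delta_e(\varepsilon)\) are non-negative by~\eqref{eq: energy dominates}, so they vanish by~\eqref{eq: minimal}. Using~\eqref{eq: energy dominates} again, we get \(D(\nabla_e)=0\) for all \(e\). The proposition now follows from Lemma~\ref{lemma: local} and~\eqref{eq: domination}.
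\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem: latent heat}]
By Proposition~\ref{proposition: energy}, the convex function \(P(\cdot,0)\) has a unique subgradient at every point. It is therefore continuously differentiable. If \(\beta_n\to\beta\), then every limit point of \(\mu^+_{\beta_n}\) lies in \(\mathcal G_\beta\). Hence \(\beta\mapsto\mu^+_\beta\langle k\rangle\) is continuous for every neutral \(k\). Since \(f^*(\nabla\theta)\) is a linear combination of neutral characters with continuous coefficients, Lemma~\ref{lemma: duality} completes the proof.
\end{proof}

\section{The string tension}\label{sec: tension}

We bound the string tension from both sides in terms of the dual model, following the arguments of~\cite{blp,lp} for the surface tension of the Ising model. We then show that \(m\) is continuous.

\begin{proposition}\label{proposition: upper}
For every \(\beta>0\), we have \(\tau(\beta)\leq-\log(1-m(\beta))\).
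\end{proposition}

\begin{proof}
Let \(R_\ell=[0,\ell]^2\times\{0\}\) and \(B=[0,\ell]^2\times[-H,H]\). By Ginibre's inequality for the gauge theory, \(\E_\beta[\mathcal W_{R_\ell}]\geq\E_{B,\beta}[\mathcal W_{R_\ell}]\). In Lemma~\ref{lemma: duality}, the twist now sits on all edges between the two halves of \(\Lambda\). Shifting the spins in the lower half moves it to the boundary. Using the symmetry \(\theta\mapsto-\theta\) if necessary, we get \(\E_{B,\beta}[\mathcal W_{R_\ell}]=Z^\pm/Z^+\), and we can apply Lemma~\ref{lemma: interface}.

Let \(m_H\coloneqq\mu^+_{\{|x|<H\}}\langle\delta_0\rangle\). All but \(O(H\ell)\) vertices \(x\in L\) satisfy \(\mu^+_\Lambda\langle\delta_x\rangle\leq m_H\), and the remaining ones satisfy \(\mu^+_\Lambda\langle\delta_x\rangle\leq m_1<1\). Hence \(\tau(\beta)\leq-\log(1-m_H)\). Now let \(H\to\infty\).
\end{proof}

\begin{proposition}\label{proposition: area}
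Let \(\beta_1<\beta_2\) and assume that \(m(\beta_2)>0\). Then there is \(c>0\) such that \(\E_{\beta_1}[\mathcal W_R]\leq e^{-c|R|}\) for all rectangles \(R\).
\end{proposition}

\begin{proof}
We may assume that \(R\) is horizontal and lies in the interior of \(B\). Let \(\beta\in[\beta_1,\beta_2]\), let \(\mu\) be the twisted system of Lemma~\ref{lemma: duality}, and let \(\mu'=\mu^+_{\Lambda,\beta}\). Then
\[
\partial_\beta\log\E_{B,\beta}[\mathcal W_R]=\sum_e\Delta_e(\varepsilon),
\]
and all terms are non-negative. In \(\mu\), shift every spin below the plane of \(R\), including the frozen ones, by \(\pm2\pi/N\), with the sign chosen so that the edges crossing \(R\) lose their twist. The other edges crossing the plane become twisted, and the numbers \(\Delta_e(\varepsilon)\) do not change. We keep the name \(\mu\) for the new system.

Let \(k_x\coloneqq(N/2)\delta_x\), so that \(e^{ik_x\cdot\theta}=\pm1\). We have \(\mu'\langle k_x\rangle\geq c_1\coloneqq\mu^+_{\beta_2}\langle k_0\rangle\), and \(c_1>0\) by~\eqref{eq: product}. Let \(r_x\coloneqq\mu\langle k_x\rangle/\mu'\langle k_x\rangle\). For an untwisted edge \(e=(x,y)\), apply~\eqref{eq: ratio} with \(k=k_x\) and \(l=k_y-k_x\). Since \(l+2k\equiv l\pmod N\), this and~\eqref{eq: energy dominates} give
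\[
c_1^2\,|r_x-r_y|\leq D(l)=\Delta_e\bigl(\cos(N\,\cdot\,/2)\bigr)\leq C\,\Delta_e(\varepsilon).
\]
Each of the \(|R|\) vertical dual lines through \(R\) consists of untwisted edges. We have \(r=1\) at its frozen top vertex and \(r=-1\) at its frozen bottom vertex. Summing along these lines, we get \(\partial_\beta\log\E_{B,\beta}[\mathcal W_R]\geq c|R|\). Integrate over \([\beta_1,\beta_2]\), use that \(\E_{B,\beta_2}[\mathcal W_R]\leq1\), and let \(B\uparrow\Z^3\).
\end{proof}

As for the Ising model~\cite{ads}, the last step uses the infrared bound~\cite{fss,fils}. We need it in the following form. Give each edge of the torus \((\Z/2n\Z)^3\) the weight \(V(\nabla\theta)e^{\lambda\cos\nabla\theta}\), where \(\lambda>0\), and \(V\) is even and positive with \(\widehat V\geq0\). The last condition makes the factors \(V\) reflection positive in planes between sites. Then the Fourier transform of the two-point function is at most \(C\lambda^{-1}|p|^{-2}\) at every non-zero momentum \(p\in(-\pi,\pi]^3\).

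\begin{proposition}\label{proposition: m}
The function \(m\) is continuous on \((0,\infty)\).
\end{proposition}

\begin{proof}
The function \(m\) is an infimum of continuous non-increasing functions, and so it is left-continuous.

Fix \(\beta\). Since \(\widehat{W_{\beta'}}=Nw_{\beta'}>0\), there is \(\lambda>0\) such that \(V=W_{\beta'}e^{-\lambda\cos}\) has \(\widehat V\geq0\) for all \(\beta'\in[\beta,\beta+1]\). Every limit point of the torus measures lies in \(\mathcal G_{\beta'}\), and so has two-point function \(G_{\beta'}\) by Proposition~\ref{proposition: energy}. Away from the origin, the spectral measure of \(G_{\beta'}\) is therefore at most \(C|p|^{-2}\,dp\). Its atom at the origin is \(\lim_{|x|\to\infty}G_{\beta'}(x)=m(\beta')^2\). For a cube \(Q\), we obtain
\[
m(\beta')^2\leq|Q|^{-2}\sum_{x,y\in Q}G_{\beta'}(x-y)\leq m(\beta')^2+C\int_{(-\pi,\pi]^3}\Bigl||Q|^{-1}\sum_{x\in Q}e^{ip\cdot x}\Bigr|^2\,\frac{dp}{|p|^2}.
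\]
The middle expression is continuous in \(\beta'\), by the proof of Theorem~\ref{theorem: latent heat}. The integral tends to zero as \(Q\uparrow\Z^3\), because \(|p|^{-2}\) is integrable. Hence \(m(\beta)^2\leq\lim_{\beta'\downarrow\beta}m(\beta')^2\), and \(m\) is right-continuous.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem: tension}]
Let \(\beta_c\coloneqq\inf\{\beta\colon m(\beta)=0\}\). For small \(\beta\) the area law holds~\cite{os}, and so \(\beta_c>0\) by Proposition~\ref{proposition: upper}. For large \(\beta\) the weight \(W_\beta/W_\beta(0)\) is close to one. Dobrushin's criterion~\cite[Chapter~8]{georgii} then shows that \(G_\beta\) decays exponentially, and so \(\beta_c<\infty\). Part~(i) follows from Proposition~\ref{proposition: area}. By Proposition~\ref{proposition: m}, we have \(m(\beta_c)=0\) and \(m(\beta)\to0\) as \(\beta\uparrow\beta_c\). Parts~(ii) and~(iii) now follow from Proposition~\ref{proposition: upper}.
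\end{proof}

\section{The mass gap}\label{sec: gap}

We first show that exponential decay of \(G_\beta\) is an open condition, by a differential inequality of the type used in~\cite{mr}. We then compare this decay with the mass gap. By Proposition~\ref{proposition: energy}, we may use \(\mu^\fr_\beta\) and \(\mu^+_\beta\) interchangeably for neutral charges.

\begin{lemma}\label{lemma: open}
Let \(I\subseteq(0,\infty)\) be a compact interval. There is \(c>0\) such that the following holds. If \(\beta\in I\), \(0<a\leq1\) and \(X\coloneqq\sum_xe^{a|x|}G_\beta(x)<\infty\), then \(G_{\beta'}\) decays exponentially for every \(\beta'\in I\) with \(\beta'\geq\beta-c/X\).
\end{lemma}

\begin{proof}
Let \(G_\Lambda(x,y)\coloneqq\mu^\fr_{\Lambda,\beta'}\langle\delta_x-\delta_y\rangle\). The even function \(\varepsilon\) is a linear combination of the functions \(s\mapsto\cos ks\), with coefficients that are bounded on \(I\). By~\eqref{eq: local covariance} with \(S=\{e\}\), and by Lemma~\ref{lemma: lebowitz},
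\[
-\partial_{\beta'}G_\Lambda(x,y)=\sum_e\Cov\bigl(\cos(\theta_x-\theta_y),\varepsilon(\nabla_e\theta)\bigr)\leq C\sum_{z\sim z'}G_\Lambda(x,z)\,G_\Lambda(z',y),
\]
where the last sum is over ordered pairs of neighbours. The function
\[
X_\Lambda(\beta')\coloneqq\max_{x\in\Lambda}\sum_{y\in\Lambda}e^{a|x-y|}G_\Lambda(x,y)
\]
is Lipschitz on \(I\), and it follows that \(-X_\Lambda'\leq CX_\Lambda^2\) almost everywhere. Since \(X_\Lambda(\beta)\leq X\), we get \(X_\Lambda(\beta')\leq2X\) whenever \(\beta'\geq\beta-1/(2CX)\). Now let \(\Lambda\uparrow\Z^3\).
\end{proof}

\begin{lemma}\label{lemma: G to gap}
If \(G_\beta\) decays exponentially, then \(\gap(\beta)>0\).
\end{lemma}

\begin{proof}
Assume that \(G_\beta(x)\leq Ce^{-a|x|}\), and let \(\mu=\mu^\fr_\beta\). Let \(k\) be a fixed neutral charge, and let \(l\) be the translate by \(x\) of another one. We apply~\eqref{eq: local covariance} once in each argument, and then Lemma~\ref{lemma: lebowitz}. In the limit \(\Lambda\uparrow\Z^3\), this gives
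\[
K\coloneqq\tfrac12\bigl(\mu\langle k+l\rangle+\mu\langle k-l\rangle\bigr)-\mu\langle k\rangle\mu\langle l\rangle=\Cov_\mu\bigl(\cos(k\cdot\theta),\cos(l\cdot\theta)\bigr)=O(e^{-2a|x|}).
\]
By~\eqref{eq: product},
\[
\bigl(\mu\langle k+l\rangle-\mu\langle k\rangle\mu\langle l\rangle\bigr)^2\leq2\,\mu\langle k+l\rangle\,K\leq2K .
\]
So covariances of neutral characters are \(O(e^{-a|x|})\). If \(f\) and \(g\) are local functions and \(|x|\) is large, then \(\Cov_\beta(f,T_xg)=\Cov_\mu(f^*,T_xg^*)\) by Lemma~\ref{lemma: duality}. Hence \(\gap(\beta)\geq a\).
\end{proof}

\begin{lemma}\label{lemma: gap to G}
Let \(\beta_j\to\beta\geq\beta_c\), and assume that \(\gap(\beta_j)>a>0\) for all \(j\). Then \(G_\beta(x)\leq2e^{-a|x|/4}\) for all \(x\).
\end{lemma}

\begin{proof}
Let \(O_r\coloneqq\cos(\theta_0-\theta_{r\mathbf e_2})\). This function is of the form \(f^*(\nabla\theta)\) for a local function \(f\). Let \(c_n\) be the covariance of \(O_r\) and \(T_{n\mathbf e_1}O_r\) under \(\mu^+_{\beta_j}\). By assumption, \(c_n=O(e^{-an})\).

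If \(\Lambda\) is symmetric about the plane \(x_1=0\), then under \(\mu^+_\Lambda\) the two sides of this plane are conditionally independent given the spins in it, and their laws are mirror images. Passing to the limit, we see that the matrix \((c_{n+n'})_{n,n'\geq0}\) is positive. In particular, \(c_n^2\leq c_0c_{2n}\leq c_{2n}\). Iterating this gives \(|c_n|\leq c_{2^in}^{1/2^i}\) for all \(i\geq1\), and so \(|c_n|\leq e^{-an}\).

This bound does not depend on \(j\) or \(r\). By the continuity of neutral expectations, it also holds under \(\mu^+_\beta\). Now let \(r\to\infty\). Since \(\mu^+_\beta\) is mixing and \(m(\beta)=0\), the covariance converges to
\[
\tfrac12G_\beta(n\mathbf e_1)^2+\tfrac12\,\mu^+_\beta\langle\delta_0+\delta_{n\mathbf e_1}\rangle^2 .
\]
Hence \(G_\beta(n\mathbf e_1)^2\leq2e^{-an}\). For a general point, we may assume that \(x_1=|x|\). Applying~\eqref{eq: product} with \(k=\delta_0-\delta_x\) and \(l=\delta_x-\delta_{2x_1\mathbf e_1}\), we get
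\[
G_\beta(x)^4\leq G_\beta(2x_1\mathbf e_1)\leq\sqrt2\,e^{-a|x|}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem: gap}]
Consider the set of \(\beta\) for which \(G_\beta\) decays exponentially. It contains all large \(\beta\), and it contains no \(\beta<\beta_c\), since \(G_\beta(x)\to m(\beta)^2\). It is an interval by monotonicity, and it is open by Lemma~\ref{lemma: open}. It is thus equal to \((\beta_+,\infty)\) for some \(\beta_+\in[\beta_c,\infty)\). Part~(i) follows from Lemma~\ref{lemma: G to gap}.

Let \(\beta\in[\beta_c,\beta_+]\). Then \(G_\beta\) does not decay exponentially. By Lemma~\ref{lemma: gap to G}, we have \(\gap(\beta_j)\to0\) for every sequence \(\beta_j\to\beta\), including the constant one. This proves~(ii) and the first claim in~(iii).

Finally, let \(\beta\in(\beta_+,\beta_++1]\) and \(0<a<\min(\gap(\beta),1)\). By Lemma~\ref{lemma: gap to G},
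\[
\sum_xe^{a|x|/8}G_\beta(x)\leq Ca^{-3}.
\]
Since \(G_{\beta_+}\) does not decay exponentially, Lemma~\ref{lemma: open} with \(I=[\beta_+,\beta_++1]\) gives \(\beta-\beta_+\geq ca^3\). This proves the second claim in~(iii).
\end{proof}

\end{document}
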